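\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, geometry}
\usepackage[colorlinks=true]{hyperref}

\title{$R$-equivalence and rational equivalence on cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\newtheorem{Lcor}[Lthm]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{definition}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}

\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Oc{{\mathcal O}}
\def\B{{\mathcal B}}
\def\eps{\varepsilon}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
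\DeclareMathOperator{\dv}{div}

\begin{document}
\maketitle

\section*{Introduction}

There are two standard equivalence relations on the rational points of a smooth projective variety $X$ over a field $K$. Two points are \textit{$R$-equivalent} if they are joined by a chain of rational curves over $K$. They are \textit{rationally equivalent} if they have the same class in the Chow group $\CH_0(X)$. The first relation implies the second, so there is a map
\[
\cl\colon X(K)/R\longrightarrow \{z\in \CH_0(X)\mid \deg z=1\}.
\]
Manin \cite{Manin} introduced $R$-equivalence in order to study cubic hypersurfaces, and already for these it is an old problem to decide when $\cl$ is injective or surjective. For cubic surfaces, injectivity would follow from the conjectural rationality of universal torsors \cite[\S 2.8]{CTS87}; see \cite{KSH} for a recent account.

Most of what is known about surjectivity also concerns surfaces. Building on work of Coray \cite{Coray}, Colliot-Th\'el\`ene \cite{CT20} showed that in characteristic $0$, every zero-cycle of degree at least $10$ on a cubic surface with a rational point is equivalent to an effective one. After a further reduction by Voisin \cite{Voisin1}, Alexeev and Schreieder \cite{AS} proved that a cubic surface with a zero-cycle of degree $1$ has a rational point. On the other hand, Voisin \cite{Voisin2} found Fano hypersurfaces of higher dimension for which no bound on the degree guarantees effectivity. For cubics of dimension at least $10$ over a $p$-adic or $C_2$ field, Madore \cite{Madore} showed that the source and target of $\cl$ are both trivial. The lower dimensions are listed as open in \cite[\S 12.6.2]{CT11}.

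From now on $K$ is an infinite field of any characteristic, and $X\subset\P^{n+1}_K$ is a smooth cubic hypersurface of dimension $n\ge 2$ with a $K$-point. Our first result solves the comparison problem whenever $n$ exceeds the $u$-invariants of the finite extensions of $K$.

\begin{Lthm}\label{Bij}
Suppose that every quadratic form in $n$ variables over a finite extension of $K$ has a nontrivial zero. Then $\cl$ is bijective. That is, every zero-cycle of degree $1$ on $X$ is rationally equivalent to a $K$-point, and rationally equivalent $K$-points are $R$-equivalent.
\end{Lthm}

\noindent The hypothesis holds if $n\ge 5$ and $K$ is a totally imaginary number field, a global function field, or a non-archimedean local field. It also holds if $K$ is a $C_i$ field and $n>2^i$.

The hypothesis is only used at the prime $2$. To explain this, recall from \cite{Manin} that taking the third intersection point with a line defines an operation $a\circ b$ on $X(K)/R$. We call a class \textit{tangential} if it has the form $a\circ a$, and we write $T(K)$ for the set of such classes. Let $h\in\CH_0(X)$ be the class cut out by a line. Our main technical result holds with no assumption on quadratic forms.

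\begin{Lthm}\label{Three}
The map $\cl$ restricts to a bijection
\[
T(K)\xrightarrow{\ \sim\ }\{z\in\CH_0(X)\mid 3z=h\}.
\]
\end{Lthm}

\noindent The group $A_0(X)$ of classes of degree $0$ is killed by $6$, and the right hand side is a coset of $A_0(X)[3]$. Manin showed that $X(K)/R$ is the product of an abelian group of exponent $2$ and a commutative Moufang loop of exponent $3$, and $T(K)$ is a copy of the second factor. So Theorem~\ref{Three} identifies that factor with $A_0(X)[3]$. (In particular it is a group. For an equivalence relation finer than $R$, Kanevsky \cite{Kanevsky} found a loop that is not associative.) The restriction to the prime $3$ is necessary, since over a general field $\cl$ need not be surjective (Example~\ref{Two}).

The proof starts from Coray's method of passing a curve through a closed point and taking the residual intersection. We use rational curves in the ambient projective space which are \textit{tangent} to $X$ at the closed point. A count of linear conditions shows that this lowers the degree of the point, whatever the dimension of $X$, and surjectivity follows. For injectivity we specialize the same curves to a conic with a chain of lines attached. This shows that the sum of $m$ tangential classes descends to the $m$th symmetric power of $X$, which gives a trace map for $R$-equivalence.

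We give two applications. The first is an effectivity statement in all dimensions, together with a descent statement which Manin \cite[\S 15]{Manin} proved for quadratic extensions.

\begin{Lcor}\label{Eff}\leavevmode
\begin{enumerate}
\item Modulo $2$-torsion, every class of positive degree in $\CH_0(X)$ is a sum of $K$-points. There is no $2$-torsion if $X$ becomes rational over an extension of odd degree, for instance if $X$ is diagonal and $n$ is even.
\item If $L/K$ is finite of degree prime to $3$, then $T(K)\to T(L)$ is injective.
\end{enumerate}
\end{Lcor}

\noindent The second concerns $p$-adic fields, with no restriction on $p$ or on the residue field. Part (2) extends a theorem of Kanevsky, Salazar, and Harvey \cite{KSH} on certain $2$-adic cubic surfaces left open by Swinnerton-Dyer \cite{SD}.

\begin{Lcor}\label{Local}
Let $K$ be a $p$-adic field.
\begin{enumerate}
\item The group $A_0(X)[3]$ is finite. If $n\ge 5$, then $A_0(X)$ is finite.
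\item Suppose that $X$ has good reduction. Then there is only one tangential class. If $n\ge5$, then there is only one $R$-equivalence class.
\end{enumerate}
\end{Lcor}

We treat the generation of zero-cycles in \S1 and construct the trace in \S2. The results above are proved in \S3. Throughout, a \textit{variety} is an integral separated scheme of finite type over a field. We fix a point $o\in X(K)$ and write $X=\{f=0\}\subset\P(V)$, where $\dim V=n+2$ and points of $\P(V)$ are lines in $V$. The differential of $f$ at a vector $\xi$ is the linear form $\ell_\xi$. A \textit{tangent line} at $x$ is a line through $x$ in the tangent hyperplane. As our fields are infinite, every rational point has a tangent line which is not contained in $X$.

\section{Rational points generate zero-cycles away from 2}

This section supplies the surjectivity in Theorem~\ref{Three}. The argument is an induction on the degree, in the style of \cite{BT} and \cite{Coray}.

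\begin{prop}\label{Gen}
Let $G\subset\CH_0(X)$ be the subgroup generated by the $K$-points. Then every element of $\CH_0(X)/G$ is killed by a power of $2$.
\end{prop}

\begin{proof}
A tangent line at $o$ which is not contained in $X$ meets $X$ only in $K$-points, so $h\in G$. Let $x$ be a closed point with residue field $L$ of degree $m$. We show that a power of $2$ kills $[x]$ modulo $G$, by induction on $m$ and for all ground fields at once. We may assume $m\ge2$.

Suppose there is a field $K\subsetneq L_1\subsetneq L$. Then $x$ lifts to a closed point of $X_{L_1}$ with residue field $L$. By induction, a power of $2$ times this point is equivalent to a combination of $L_1$-points. These push forward to multiples of closed points of $X$ of degree $<m$, and we conclude by induction again. So we may assume that $L=K[t]/(P)$, with $P$ monic of degree $m$.

Choose $\xi\in V\otimes L$ representing $x$, and let $A=K[t]/(P^2)$. As $X$ is smooth, $\xi$ lifts to $\tilde\xi\in V\otimes A$ with $f(\tilde\xi)=0$. Consider the polynomials $\varphi\in V[t]$ of degree $\le m$ such that
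\begin{enumerate}
\item[(a)] the image of $\varphi$ in $V\otimes L$ lies in $L\xi$,
\item[(b)] $\ell_{\tilde\xi}(\varphi)=0$ in $A$, and
\item[(c)] the coefficient of $t^m$ in $\varphi$ lies in the line $o\subset V$.
\end{enumerate}
Condition (a) consists of $(n+1)m$ linear equations over $K$. If it holds, then $\varphi=a\tilde\xi+P\eta$ in $V\otimes A$, for some $a\in A$ and $\eta\in V\otimes L$. Since $\ell_{\tilde\xi}(\tilde\xi)=3f(\tilde\xi)=0$, we have
\[
\ell_{\tilde\xi}(\varphi)=P\,\ell_\xi(\eta)\quad\text{and}\quad f(\varphi)=a^2P\,\ell_\xi(\eta)\quad\text{in }A.
\]
So (b) adds $m$ equations, and it implies that $P^2$ divides $f(\varphi)$. Condition (c) adds $n+1$ equations. In total there are $(n+2)(m+1)-1$ equations in $(n+2)(m+1)$ unknowns, so there is a solution $\varphi\ne0$.

Suppose that $P$ divides $\varphi$. Then $\varphi=Pv$ where $v$ spans $o$, and (b) says that $\ell_\xi(v)=0$. Thus the line over $L$ which joins $x$ to $o$ is tangent at $x$. In $\CH_0(X_L)$ we get $[x]=[o]$ if this line lies in $X_L$, and $2[x]+[o]=h$ if it does not. Pushing forward gives $2[x]\in G$.

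Otherwise, divide $\varphi$ by the greatest common divisor of its coordinates, which is prime to $P$. We obtain a morphism $\varphi\colon\P^1\to\P(V)$ of degree $e\le m$ which maps the closed point $(P)$ isomorphically to $x$. If its image lies in $X$, then $[x]=m[\varphi(\infty)]\in G$. If not, then $\varphi^*X=2(P)+D$ with $D$ effective of degree $3e-2m$, and
\[
2[x]+\varphi_*[D]=eh\quad\text{in }\CH_0(X).
\]
When $e<m$ we have $\deg D<m$. When $e=m$ we have $\deg D=m$, but (c) gives $\varphi(\infty)=o$, so $D$ contains the rational point $\infty$. In both cases every point of $D$ has degree $<m$, and the induction hypothesis applies.
\end{proof}

\section{Sums of tangential classes descend to symmetric powers}

In this section we show that tangential classes form a group, and that the sum of $m$ points is defined on unordered configurations (Proposition~\ref{Trace}).

We will need to evaluate rational maps at points where they are not defined. This is possible up to $R$-equivalence. Let $\B$ be the category obtained from the category of smooth $K$-varieties by inverting the birational morphisms. Every rational map of smooth varieties defines a morphism in $\B$. We use the following theorem of Kahn and Sujatha, which builds on work of Asok and Morel \cite{AM} and holds over any field.

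\begin{thm}[{\cite[Thm.~6.6.3]{KS}}]\label{KS}
If $U$ and $Y$ are smooth $K$-varieties and $Y$ is proper, then rational maps induce a bijection $Y(K(U))/R\to\Hom_\B(U,Y)$.
\end{thm}

For a smooth variety $U$ with function field $F$, we write
\[
M(U)=M(F)=\Hom_\B(U,X)=X(F)/R .
\]
If $Y$ is a smooth variety, $\mu\in M(Y)$, and $y\in Y(F)$, then composition in $\B$ gives a class $\mu(y)\in M(F)$. When $Y$ is not proper, $R$-equivalence on $Y(F)$ is generated by pairs of values of rational maps $\P^1_F\dashrightarrow Y$ at $F$-points where they are defined.

\begin{lem}\label{Inv}
The class $\mu(y)$ depends only on the $R$-equivalence class of $y\in Y(F)$.
\end{lem}

\begin{proof}
An $F(u)$-point of $X$ is a morphism $g\colon\P^1_F\to X$, and $s\mapsto g(su)$ joins it to $g(0)$. So the pullback $M(U)\to M(U\times\P^1)$ is surjective. Now let $\gamma\colon\P^1_F\dashrightarrow Y$ be defined at $a,b\in\P^1(F)$. After shrinking $U$, it spreads out to a morphism on an open subset of $U\times\P^1$ containing the sections $a$ and $b$. The composite of $\gamma$ and $\mu$ is pulled back from some $\mu_0\in M(U)$. Hence $\mu(\gamma(a))=\mu_0=\mu(\gamma(b))$.
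\end{proof}

If the line through two distinct points $x,y$ is not contained in $X$, we write $x\circ y$ for the third intersection point. This is a rational map $X\times X\dashrightarrow X$. By Theorem~\ref{KS} we have $\Hom_\B(U,X^k)=M(U)^k$, so we get an operation $\circ$ on $M(U)$ which commutes with all pullbacks. For the same reason, an identity in $k$ variables holds in every $M(U)$ once it holds for $k$ independent generic points of $X$. We write $\bar a=a\circ a$.

\begin{lem}\label{Ident}
Let $F$ be the function field of a smooth variety.
\begin{enumerate}
\item If a line over $F$ is not contained in $X$ and cuts out $x+y+z$ with $x,y,z\in X(F)$, then $x\circ y=z$ in $M(F)$.
\item For $a,b,c\in M(F)$ we have
\[
a\circ b=b\circ a,\qquad a\circ(a\circ b)=b,\qquad (a\circ b)\circ(a\circ c)=\bar a\circ(b\circ c).
\]
In particular $\overline{a\circ b}=\bar a\circ\bar b$.
\item For $a\in M(F)$ we have $\bar a\circ\bar a=\bar a$.
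\end{enumerate}
\end{lem}

\begin{proof}
These facts go back to \cite{Manin}, and we include the proofs in our setting. A point of the blow-up of $X\times X$ along the diagonal determines a line. The third intersection point is a morphism on the open set where this line is not contained in $X$. This open set is smooth and birational to $X\times X$, which gives (1).

Three independent generic points of $X$ lie on a smooth plane section, by Bertini's theorem. The identities in (2) hold for the chord and tangent law on a smooth plane cubic, so (2) follows from (1).

For (3), we may take $F=K(X)$ and let $a$ be the class of the generic point $x$. Let $C$ be the tangent hyperplane section at $x$. In affine coordinates centered at $x$ it has an equation $q+c=0$, where $q$ and $c$ are forms of degrees $2$ and $3$ in $n$ variables. If $q=0$, then a general tangent line cuts out $3x$, so $\bar a=a$ and we are done. Otherwise $q$ and $c$ are coprime. For $n=2$ this holds because $x$ lies on none of the $27$ lines, and for $n\ge3$ it holds because hyperplane sections of $X$ are geometrically integral. So $C$ is geometrically integral, and projection from $x$ shows that it is $F$-rational. By (1), every $F$-point of the dense affine open subset $C^0\subset C$ where $c\ne0$ has class $\bar a$. The line through two general points of $C^0(F)$ meets $X$ in a third point of $C^0(F)$, and (3) follows.
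\end{proof}

Let $T(U)=T(F)\subset M(F)$ be the set of classes $\bar a$. By Lemma~\ref{Ident}, it is also the set of classes with $\bar a=a$, and it is closed under $\circ$. Let $C_k$ be the quotient by $S_k$ of the complement of the diagonals in $X^k$. This is a smooth variety, which parametrizes unordered sets of $k$ distinct points.

\begin{construction}\label{Res}
Let $F\supset K$ be a field, let $m\ge2$, and let $x_1,\dots,x_m,y\in X(F)$. Let $\ell_i$ be an equation of the tangent hyperplane at $x_i$. Given distinct points $t_1,\dots,t_m,s\in\P^1(F)$, consider the sections $\varphi\in V\otimes H^0(\P^1_F,\Oc(m))$ such that
\[
\varphi(t_i)\in x_i,\qquad \mathrm{ord}_{t_i}\,\ell_i(\varphi)\ge2,\qquad \varphi(s)\in y. \tag{$\ast$}
\]
As in \S1, this is a system of $(n+2)(m+1)-1$ linear equations. It forces $f(\varphi)$ to vanish at $s$, and to order at least $2$ at each $t_i$. We say that $(t_1,\dots,t_m,s)$ is \textit{good} if
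\begin{enumerate}
\item the solution $\varphi$ is unique up to a scalar, and $f(\varphi)\ne0$;
\item the divisor $D=\dv f(\varphi)-2\sum t_i-s$ is geometrically reduced and does not contain $s$;
\item $\varphi$ has no zero on $D$, and it maps the geometric points of $D$ injectively to $X$.
\end{enumerate}
The divisor $D$ has degree $m-1$, so in this case we obtain a \textit{residual} point
\[
\rho=\varphi(D)\in C_{m-1}(F).
\]
Uniqueness in (1) means that the linear system has maximal rank. So the good parameters form an open subset $\Omega\subset(\P^1_F)^{m+1}$, and $\rho$ is a morphism on $\Omega$. The construction is invariant under $\mathrm{PGL}_2$ and under permutations of the pairs $(x_i,t_i)$.
\end{construction}

The next lemma computes the $R$-equivalence class of the residual by a degeneration.

\begin{lem}\label{Degen}
Let $F=K(X^{m+1})$, let $x_1,\dots,x_{m+1}\in X(F)$ be the projections, and take $y=x_{m+1}$. Then $\Omega$ is nonempty. For every point of $\Omega(F)$, the residual $\rho$ is $R$-equivalent in $C_{m-1}(F)$ to
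\[
\{\,p,\ x_3\circ x_4,\ x_4\circ x_5,\ \dots,\ x_m\circ x_{m+1}\,\},
\]
where $p=x_3\circ((x_1\circ x_1)\circ(x_2\circ x_2))$ is computed on the plane section through $x_1,x_2,x_3$.
\end{lem}

\begin{proof}
Any two $F$-points of $\Omega$ are $R$-equivalent in $\Omega$, so it is enough to find one for which the statement holds. We use the same letters for points and for chosen vectors representing them, and we argue by induction on $m$.

For $m=2$, take $(t_1,t_2,s)=(0,\infty,1)$. The solutions of $(\ast)$ are
\[
\varphi=a_1(1-t)x_1+a_2t(t-1)x_2+bty,
\]
where $a_2\ell_1(x_2)=b\ell_1(y)$ and $a_1\ell_2(x_1)=b\ell_2(y)$. The four values of $\ell_1$ and $\ell_2$ here are nonzero, since the points are generic. So $\varphi$ is unique up to a scalar, and it parametrizes a smooth conic. This conic meets the plane section in $2x_1+2x_2+y+p$. We have $p\ne y$, because this holds for three general points on any smooth plane cubic. Thus the parameter is good and $\rho=p$.

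Let $m\ge3$, and write $x=x_m$ and $\ell=\ell_m$. Apply the induction hypothesis over $F_0=K(X^m)$ to the points $x_1,\dots,x_{m-1}$, with $x$ in the role of $y$. Choose a good parameter $(t_1,\dots,t_{m-1},0)$ over $F_0$, with solution $\psi_0$, divisor $D_0$, and residual $\rho_0$. By (2), $f(\psi_0)$ has a simple zero at $0$. So we may normalize $\psi_0(0)=x$, and then $\ell(\psi_0'(0))\neq0$.

We now work over $F(\eps)$. Keep $t_1,\dots,t_{m-1}$, and put $t_m=0$ and $s=\eps$. A polynomial of degree $\le m$ whose value at $0$ is a multiple of $x$ can be written uniquely as
\[
\varphi(t)=t\psi(t)-\eps a x,
\]
where $\deg\psi\le m-1$ and $a$ is a scalar. Then $(\ast)$ consists of the conditions at $t_1,\dots,t_{m-1}$, together with
\[
\ell(\psi(0))=0\quad\text{and}\quad\psi(\eps)=ax+by \tag{$\ast\ast$}
\]
for some scalar $b$. These are $(n+2)m+1$ linear equations in the $(n+2)m+2$ unknowns $(\psi,a,b)$, with coefficients in $F[\eps]$. At $\eps=0$ they force $b=0$, because $\ell(x)=0$ and $\ell(y)\neq0$. What remains is the system that defines $\psi_0$. So the solutions at $\eps=0$ are the multiples of $(\psi_0,1,0)$, and the system has maximal rank there. Hence the solution over $F(\eps)$ is unique up to a scalar, and we may choose it to be regular at $\eps=0$ with value $(\psi_0,1,0)$.

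Modulo $\eps$ we have $f(\varphi)=t^3f(\psi_0)\ne0$. So $D$ extends to a relative divisor over $F[[\eps]]$, whose special fiber is $D_0+(0)$. This fiber is geometrically reduced. Therefore $D$ is \'etale over $F[[\eps]]$, and it splits as $D'\sqcup\{r\}$, where $D'$ lifts $D_0$ and $r\in\eps F[[\eps]]$. The section $\varphi$ has no zero on $D'$, and $\varphi(D')$ specializes to $\rho_0$.

It remains to follow the point $\varphi(r)$. Applying $\ell$ to $(\ast\ast)$ gives $b=\beta\eps+O(\eps^2)$, where $\beta=\ell(\psi_0'(0))/\ell(y)\ne0$. Hence
\[
\varphi(\eps)=\eps by=\beta\eps^2y+O(\eps^3)\quad\text{and}\quad\varphi'(\eps)=x+O(\eps).
\]
So as a polynomial in a new variable $\sigma$,
\[
\eps^{-2}\varphi(\eps+\eps^2\sigma)=\beta y+\sigma x+O(\eps).
\]
The line through $x$ and $y$ meets $X$ in three distinct points. Thus $f(\beta y+\sigma x)$ has a simple root $\sigma_0\ne0$, corresponding to $x\circ y$. By Hensel's lemma, $f(\varphi)$ has a root $\eps+\eps^2\sigma$ with $\sigma\in\sigma_0+\eps F[[\eps]]$. This root is divisible by $\eps$ and differs from $0$ and $\eps$, so it is $r$. It follows that $r\ne s$, that $\varphi(r)\neq0$, and that the point $\varphi(r)$ specializes to $x\circ y$.

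As $y$ is generic over $F_0$, the point $x\circ y$ is not algebraic over $F_0$. In particular it does not belong to $\rho_0$. So our parameter over $F(\eps)$ is good, and its residual defines a rational curve in $C_{m-1}$ which is regular at $\eps=0$, with value $\rho_0\cup\{x\circ y\}$. A general value $\eps\in F$ gives a point of $\Omega(F)$. By induction, a chain of rational curves in $C_{m-2}$ over $F_0$ joins $\rho_0$ to $\{p,x_3\circ x_4,\dots,x_{m-1}\circ x_m\}$. The point $x\circ y$ belongs to no configuration defined over $F_0$, so we can adjoin it along this chain. This completes the induction.
\end{proof}

Let $e=\bar o\in T(K)$. For $a,b\in T(U)$, define $a+b=e\circ(a\circ b)$.

\begin{lem}\label{Group}
This makes $T(U)$ an abelian group of exponent dividing $3$, with zero element $e$, and $a\circ b=-a-b$.
\end{lem}

\begin{proof}
The third intersection point defines a class $\mu\in M(C_2)$, and $\mu(\{u,v\})=u\circ v$. Take $m=3$ in Lemma~\ref{Degen}. By Lemmas~\ref{Inv} and \ref{Ident},
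\[
\overline{\mu(\rho)}=\bigl(\bar x_3\circ(\bar x_1\circ\bar x_2)\bigr)\circ(\bar x_3\circ\bar x_4)=\bar x_3\circ\bigl((\bar x_1\circ\bar x_2)\circ\bar x_4\bigr).
\]
The residual does not depend on the order of the pairs $(x_i,t_i)$, so the right hand side is symmetric in $x_1,x_2,x_3$. This is an identity for independent generic points, and so it holds in every $M(U)$. Substituting $(a,b,c,e)$ shows that $c\circ(a+b)$ is symmetric in $a,b,c\in T(U)$. Hence the commutative operation $+$ is associative. Finally,
\[
e+a=e\circ(e\circ a)=a,\qquad 2a=e\circ a,\qquad 3a=e\circ((e\circ a)\circ a)=e\circ e=e,
\]
and $a\circ b=e\circ(a+b)=2(a+b)$.
\end{proof}

We can now construct the trace.

\begin{prop}\label{Trace}
For every $m\ge1$ there is a class $\nu_m\in T(C_m)$ whose pullback to $X^m$ is $\bar x_1+\dots+\bar x_m$.
\end{prop}

\begin{proof}
Take $\nu_1=\bar x_1$. Let $m\ge2$, and use the notation of Lemma~\ref{Degen}. The group $S_m$ acts on $F$ by permuting $x_1,\dots,x_m$, with fixed field $E=K(C_m\times X)$. Consider the tuples $(t_1,\dots,t_m)\in F^m$ with $g(t_i)=t_{g(i)}$ for all $g\in S_m$. By Galois descent they form an $E$-vector space which spans $F^m$, so they are Zariski dense in $\A^m_F$. The set $\Omega$ is nonempty and $\mathrm{PGL}_2$-invariant, so we can choose such a tuple with $(t_1,\dots,t_m,\infty)$ good. Its residual is invariant under $S_m$, and thus $\rho\in C_{m-1}(E)$.

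Let $\mu=\nu_{m-1}(\rho)\in T(C_m\times X)$. By Lemmas~\ref{Inv}, \ref{Degen}, and \ref{Group}, the pullback of $\mu$ to $X^{m+1}$ is
\[
(\bar x_1+\bar x_2-\bar x_3)-\sum_{i=3}^m(\bar x_i+\bar x_{i+1})=\bar x_1+\dots+\bar x_m-\bar x_{m+1}.
\]
As $\bar o=0$, we can take $\nu_m$ to be the restriction of $\mu$ to $C_m\times\{o\}$.
\end{proof}

\section{Rational equivalence on cubic hypersurfaces}

We now prove the results stated in the introduction. A rational equivalence may pass through nonreduced or inseparable cycles, where the symmetric power of $X$ is singular. To apply the trace we replace such cycles by complete intersection schemes, which have smooth parameter spaces.

\begin{definition}
A \textit{cluster} is a finite local complete intersection $K$-scheme together with a morphism to $X$. Its \textit{cycle} is the pushforward of its fundamental cycle to $X$. A cluster is \textit{split} if it is a disjoint union of copies of $\Spec K$. Two clusters are \textit{directly linked} if they are the fibers at two $K$-points of a finite flat family $\mathcal Z\to W$ with a morphism $\mathcal Z\to X$, where $W\subset\P^1$ is open. We write $\approx$ for the equivalence relation which this generates. It is compatible with disjoint unions.
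\end{definition}

\begin{lem}\label{Split}
If two split clusters satisfy $(x_1,\dots,x_m)\approx(y_1,\dots,y_m)$, then $\sum\bar x_i=\sum\bar y_i$ in $T(K)$.
\end{lem}

\begin{proof}
Let $H$ be the open subscheme of the Hilbert scheme of $m$ points on $X\times\A^N$ which parametrizes local complete intersections. It is smooth, since the obstructions lie in $H^1$ of the normal bundle of a finite scheme. We may assume that each family in the given chain has an affine base $W$. For $N$ large, each of them then embeds in $W\times\A^N$, and so gives a rational curve in $H$. Two embeddings $\iota,\iota'$ of one cluster in $\A^N$ are joined by the maps $(1-u)\iota+u\iota'$, which are embeddings for $u$ in an open set containing $0$ and $1$. So the two split clusters lift to $R$-equivalent points $\zeta,\zeta'\in H(K)$.

Let $H^0$ be the connected component containing $\zeta$ and $\zeta'$. It is a smooth variety. Let $U$ be the complement of the diagonals in $(X\times\A^N)^m$. The morphism $U\to H$ lands in $H^0$, and $\zeta$ and $\zeta'$ lift to $K$-points of $U$. Projection to $X$ gives a rational map $H^0\dashrightarrow C_m$, which is defined at the image of the generic point of $U$. Let $\nu\in T(H^0)$ be the pullback of $\nu_m$. By Proposition~\ref{Trace}, the pullback of $\nu$ to $U$ is the sum of the tangential classes of the $m$ projections to $X$. Hence $\nu(\zeta)=\sum\bar x_i$ and $\nu(\zeta')=\sum\bar y_i$. These agree by Lemma~\ref{Inv}.
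\end{proof}

\begin{lem}\label{Cycle}
Let $Z$ be a cluster whose local rings have principal maximal ideals, and let $\sum n_x[x]$ be its cycle. Then $Z\approx\coprod_x(\Spec\kappa(x))^{\sqcup n_x}$.
\end{lem}

\begin{proof}
First let $\Spec L\to X$ be a point over a finite extension, and let $P\in L[t]$ be monic of degree $k$. Choose a monic $P_1$ of degree $k$ with distinct roots in $K$. The family $(1-u)P+uP_1=0$ links $\Spec L[t]/(P)$ to $k$ copies of $\Spec L$.

We may assume that $Z=\Spec A$, where $A$ is local of length $k$, with maximal ideal $\mathfrak m$ and residue field $L$. The Rees algebra $A[u,\mathfrak m u^{-1}]\subset A[u,u^{-1}]$ is an $A$-algebra which is finite and flat over $K[u]$. Its fiber at $u=1$ is $A$. Its fiber at $u=0$ is $\mathrm{gr}_{\mathfrak m}A\cong L[t]/(t^k)$, on which $A$ acts through $L$. By the first paragraph, $Z$ is equivalent to $k$ copies of $\Spec L$. Finally, write $L$ as a tower of simple extensions of the residue field of its image in $X$, and apply the first paragraph to each step.
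\end{proof}

\begin{lem}\label{Compl}
For every closed point $x\in X$, there is a cluster $Z$ such that $\Spec\kappa(x)\sqcup Z$ is equivalent to a split cluster.
\end{lem}

\begin{proof}
For large $d$, take $n$ general forms of degree $d$ vanishing at $x$. They cut out a finite subscheme $\Spec\kappa(x)\sqcup Z$ of $X$. The $n$-tuples of forms of degree $d$ which cut out a finite subscheme form an open subset of an affine space, and these subschemes form a finite flat family over it. So any two of them are directly linked. If each form is a product of $d$ general linear forms, then the subscheme is a disjoint union of $d^n$ sections of $X$ by lines. By the case $d=1$, each of these is linked to the section by a tangent line at $o$ not contained in $X$. That section is equivalent to a split cluster by Lemma~\ref{Cycle}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Three}]
For $a,b\in M(K)$ we have
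\[
\cl(a\circ b)=h-\cl(a)-\cl(b).
\]
Indeed, if $a\ne b$ then the line through representatives of $a$ and $b$ is not contained in $X$. If $a=b$ we can use a tangent line not contained in $X$. In both cases Lemma~\ref{Ident}(1) applies. It follows that $3\cl(a)=h$ for $a\in T(K)$, and that
\[
\theta\colon T(K)\to A_0(X)[3],\qquad \theta(a)=\cl(a)-\cl(e)
\]
is a group homomorphism. We must show that $\theta$ is bijective.

Let $\alpha\in A_0(X)[3]$. By Proposition~\ref{Gen}, we can write $2^k\alpha=\sum n_i([x_i]-\cl(e))$ with $x_i\in X(K)$. Since $h=3\cl(e)$, we have $\theta(\bar x_i)=-2([x_i]-\cl(e))$. So $2^{k+1}\alpha=\pm\alpha$ lies in the image of $\theta$, and $\theta$ is surjective.

For injectivity, let $x,y\in X(K)$ be rationally equivalent. We claim that $\bar x=\bar y$. There is a disjoint union $\Gamma$ of regular projective curves, with a morphism to $X$ and a finite flat morphism to $\P^1$, whose fibers $\Gamma_0$ and $\Gamma_\infty$ have cycles differing by $[x]-[y]$. Thus $x\sqcup\Gamma_\infty$ and $y\sqcup\Gamma_0$ have the same cycle. By Lemma~\ref{Cycle},
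\[
x\sqcup\Gamma_\infty\approx y\sqcup\Gamma_0\approx y\sqcup\Gamma_\infty.
\]
By Lemmas~\ref{Cycle} and \ref{Compl}, there is a cluster $Z$ such that $\Gamma_\infty\sqcup Z$ is equivalent to a split cluster $S$. Hence $x\sqcup S\approx y\sqcup S$. Applying Lemma~\ref{Split} and cancelling the contribution of $S$ in the group $T(K)$ proves the claim. If $x$ and $y$ represent tangential classes, then those classes are $\bar x$ and $\bar y$. So $\theta$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Bij}]
Let $L/K$ be finite and let $x\in X(L)$. We claim that the class of $x$ is tangential. As in Lemma~\ref{Ident}, write the tangent hyperplane section at $x$ as $q+c=0$, where $q$ is a quadratic form in $n$ variables. A nontrivial zero of $q$ gives a tangent line $\lambda$ which either cuts out $3x$ or lies in $X_L$. In the first case $\bar x=x$. In the second case, choose a pencil of tangent lines $\lambda_u$ at $x$, with $\lambda_0=\lambda$ and with general member not contained in $X_L$. The residual point of $\lambda_u$ extends to a morphism $\P^1_L\to X_L$. Its general value has class $\bar x$. Its value at $u=0$ lies on $\lambda$, and so is $R$-equivalent to $x$. This proves the claim.

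Taking $L=K$ gives $X(K)/R=T(K)$. Taking $L$ to be the residue field of a closed point $x$ and pushing forward gives $3[x]=\deg(x)h$. So every class $z$ of degree $1$ satisfies $3z=h$, and Theorem~\ref{Three} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Eff}]
Let $x$ be a closed point. Over its residue field we have $h=3\cl(\bar x)=3h-6[x]$. So $6[x]=2\deg(x)h$ in $\CH_0(X)$, and $A_0(X)=A_0(X)[2]\oplus A_0(X)[3]$. Let $z$ have degree $d\ge1$. Then $z-(d-1)[o]$ differs from an element of $\cl(e)+A_0(X)[3]$ by $2$-torsion. That element is the class of a $K$-point by Theorem~\ref{Three}.

If $X_L$ is rational then $A_0(X_L)=0$, so $[L:K]$ kills $A_0(X)$. A diagonal cubic becomes the Fermat cubic over a tower of cubic extensions. The Fermat cubic of even dimension $n$ contains two disjoint linear spaces of dimension $n/2$ whose union is defined over the ground field, so it is rational. This proves (1). For (2), the kernel of $A_0(X)\to A_0(X_L)$ is killed by $[L:K]$, so it meets $A_0(X)[3]$ trivially. Now apply Theorem~\ref{Three}.
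\end{proof}

\begin{proof}[Proof of Corollary~\ref{Local}]
A smooth cubic hypersurface of dimension at least $2$ is separably rationally connected in any characteristic. Indeed, a smooth linear section of dimension $2$ is geometrically rational and has ample normal bundle, so its very free curves remain very free in the hypersurface. By Koll\'ar \cite{Kollar99}, a smooth projective rationally connected variety over a $p$-adic field has finitely many $R$-equivalence classes. By Koll\'ar and Szab\'o \cite{KSz}, it has $A_0=0$ if it has a smooth projective separably rationally connected reduction. Both parts now follow from Theorems~\ref{Bij} and \ref{Three}.
\end{proof}

We finish by showing that the hypothesis in Theorem~\ref{Bij} cannot be dropped.

\begin{example}\label{Two}
Let $K=\R((\pi))$, and let $X\subset\P^3_K$ be the surface
\[
x^3-3w^2x+\tfrac52w^3+\pi y^3+\pi^2z^3-3\pi wyz=0.
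\]
Let $X_0$ be the real surface obtained by setting $\pi=1$. Over $L=\R((\pi^{1/3}))$, rescaling $y$ and $z$ identifies $X_L$ with $(X_0)_L$. The surface $X_0$ is smooth: its section by $w=0$ is smooth, the critical values of $x^3-3x+\frac52$ are $\frac12$ and $\frac92$, and those of $y^3+z^3-3yz$ are $0$ and $-1$.

In the chart $w=1$, consider the compact region
\[
0\le x\le2,\qquad y,z\ge0,\qquad y^3+z^3\le3yz.
\]
The equation of $X_0$ is positive on its boundary and negative at $(1,1,1)$. So the real points of $X_0$ in this region form a nonempty open and closed subset $\Sigma\subset X_0(\R)$.

After the rescaling, the nonzero coordinates of a $K$-point of $X$ have valuations $0,0,\frac13,\frac23$ modulo $\Z$, respectively. The points $(0:0:1:0)$ and $(0:0:0:1)$ are not on $X_0$. So every $K$-point specializes to the unique real point $p_0$ of $X_0$ with $y=z=0$. This point is not in $\Sigma$, and it is itself a $K$-point of $X$. On the other hand, a point $q\in\Sigma$ gives an $L$-point of $X$, and hence a zero-cycle $Z$ of degree $3$. As $L\otimes_KL\cong L\times(L\otimes_\R\C)$, the cycle $Z_L$ specializes to $q$ plus the norm of a complex point. The parity of the number of points in $\Sigma$ is invariant under rational equivalence on $X_0$ \cite{CTI}. Therefore $Z-2[p_0]$ has degree $1$ and is not rationally equivalent to a $K$-point.
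\end{example}

\begin{remark}
Outside the range of Theorem~\ref{Bij}, our argument does not decide whether $\cl$ is injective on the factor of exponent $2$. Nor does it give a bound for the degrees needed to represent the classes in $A_0(X)[2]$.
\end{remark}

\begin{remark}
The count of equations in Proposition~\ref{Gen} has no slack. Without condition (c) the residual divisor would again have degree $m$, and it is the point $o$ which lowers the degree. In particular the method does not prove the Cassels--Swinnerton-Dyer conjecture, which predicts that a cubic hypersurface with a zero-cycle of degree $1$ has a rational point.
\end{remark}

\end{document}
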